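# Complex interpolation does not preserve compactness, and $H^\infty$ fails the approximation property

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a linear operator between two Banach couples that is compact at both endpoints and is not compact between the complex interpolation spaces for any $\theta\in(0,1)$. This answers the compactness problem left open by Calderón in 1964. The same construction shows that the space $H^\infty$ of bounded analytic functions on the disc fails the approximation property. In the positive direction, compactness at one endpoint does interpolate if the corresponding regularized target space has the approximation property.

## 1. Introduction

All Banach spaces are complex, and $[X_0,X_1]_\theta$ is Calderón's complex interpolation space [Ca, BL].

Interpolation formulas, such as those of Sickel, Skrzypczak and Vybíral [SSV] for weighted and radial Besov and Lizorkin–Triebel spaces, serve to transfer properties of operators from the endpoints to the spaces in between. Boundedness always transfers. Whether compactness does has been open since [Ca].

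> **Calderón's problem.** Let $T:X_0+X_1\to Y_0+Y_1$ be linear, compact from $X_0$ to $Y_0$, and bounded (or even compact) from $X_1$ to $Y_1$. Is $T:[X_0,X_1]_\theta\to[Y_0,Y_1]_\theta$ compact?

For the real method the answer is yes [Cw2, CKS]. For the complex method, the main known positive cases are these:

- the target couple has an approximation scheme controlled on both of its spaces (Calderón [Ca]);
- $X_0$ is a UMD space, or $(X_0,X_1)$ is a lattice couple, or $Y_0=[Z,Y_1]_\alpha$ for some $Z$ (Cwikel and Kalton [CK]);
- the target is $(FL^\infty,FL^\infty_1)$ (Cwikel and Janson [CJ]), or a lattice couple satisfying a mild condition (Cwikel [Cw3]);
- $Y_0$ is a UMD space (Cwikel and Rochberg [CR]).

The survey [CR] gives the history and records that Kalton expected a counterexample. The problem is described as open in November 2026 in [Ma]. We solve it.

**Theorem A.** *There are Banach couples $(X_0,X_1)$, $(Y_0,Y_1)$ and a linear operator $T:X_0+X_1\to Y_0+Y_1$ such that $T:X_j\to Y_j$ is compact for $j=0,1$, while $T:[X_0,X_1]_\theta\to[Y_0,Y_1]_\theta$ is not compact for any $\theta\in(0,1)$. One can take all four spaces separable and reflexive, and $T$ an inclusion map.*

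The preprint [Pu] asserts the opposite answer. The proof of its Proposition 1 treats coordinate functionals that are continuous for the intersection norm as if they were continuous for an endpoint norm, which does not follow.

A Banach space has the *approximation property* (AP) if its identity can be approximated uniformly on each compact set by bounded finite rank operators. Enflo [En] found the first space without AP, and Szankowski [Sz] showed that $B(\ell^2)$ fails it. The question for $H^\infty=H^\infty(\mathbb D)$ has been open since the 1970s; see [Pe, Br]. The best known result is that of Bourgain and Reinov [BR], that $H^\infty$ has AP "up to a logarithm". Jones [Jo] proved that BMO has AP.

**Theorem B.** *$H^\infty$ does not have the approximation property.*

The two problems are linked by the next result. Let $Y_0^\circ$ be the closure of $Y_0\cap Y_1$ in $Y_0$.

**Theorem C.** *Suppose that $Y_0^\circ$ has AP. If $T:X_0+X_1\to Y_0+Y_1$ is compact from $X_0$ to $Y_0$ and bounded from $X_1$ to $Y_1$, then $T:[X_0,X_1]_\theta\to[Y_0,Y_1]_\theta$ is compact for all $\theta\in(0,1)$.*

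Unlike Calderón's condition, this requires no bound for the approximating operators on $Y_1$. For example, the weighted spaces $B^s_{p,q}(\mathbb R^d,w)$ and $F^s_{p,q}(\mathbb R^d,w)$ of [SSV] have wavelet bases when $1\le p,q<\infty$. Any of them can serve as $Y_0$, with any $Y_1$ for which $Y_0\cap Y_1$ is dense in $Y_0$.

### The kernel theorem

A function on $\Sigma\times\Sigma$, where $\Sigma$ is a set, has *finite rank* if it is a finite sum of products $f(x)g(y)$ of bounded functions. We call it *approximable* if it is a uniform limit of finite rank functions. The columns $k(\cdot,y)$ of an approximable kernel form a relatively compact subset of $\ell^\infty(\Sigma)$.

Let $\mathbb N=\{1,2,\dots\}$ and let $\mathbb T$ be the unit circle. Theorems A and B both follow from this statement.

**Theorem D.** *There are polynomials $A_{lm}\in z^lw^m\,\mathbb C[z,w]$ and trigonometric polynomials $b_m$, for $l,m\in\mathbb N$, with $0\le b_m\le1$ on $\mathbb T$ and $b_m(1)=1$, such that*
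$$k\big((l,z),(m,w)\big)=A_{lm}(z,w)+\delta_{lm}\,b_m(z\bar w)$$
*is an approximable kernel on $\Sigma=\mathbb N\times\mathbb T$.*

In particular, the $A_{lm}$ are uniformly bounded on $\mathbb T^2$.

To prove it we build kernels $B_0,B_1,\dots$ from the levels of a binary tree. The kernel $B_0$ has rank one. Each difference $B_n-B_{n+1}$ is analytic in both variables, up to a small error of finite rank. What remains at the last level is rotation invariant if $l=m$, and is zero otherwise.

The telescoping is in the spirit of Enflo and Davie [En, Da]. Lemma 1 is related to the Rudin–Shapiro type constructions in [Fo]. Lemma 2 is the standard empirical method. The lacunary substitution in §3.5 is the usual passage from Hardy martingales to $H^\infty$.

**Notation.** Integrals over $\mathbb T$ use normalized measure, and $\langle f,g\rangle=\int f\bar g$. The letter $C$ denotes absolute constants. A *$*$-polynomial* is a polynomial in some complex variables and their conjugates. The Fejér kernel is $F_D(s)=\sum_{|j|<D}(1-|j|/D)s^j$.

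## 2. Three lemmas

The first lemma says that a sum of mean zero terms can be tracked by analytic terms, each chosen before its own argument is known.

**Lemma 1.** *Fix $J,D\in\mathbb N$. Let $\xi_1,\dots,\xi_J$ be trigonometric polynomials of degree at most $D$, with mean zero and $\|\xi_j\|_\infty\le2$. Let $s_1,\dots,s_J\in\mathbb T$. There are $P_j\in\operatorname{span}\{s,\dots,s^D\}$ with*
$$\Big|\sum_{j=1}^J\big(\xi_j(s_j)-P_j(s_j)\big)\Big|\le C\sqrt J\,\log(2D).$$
*The coefficients of $P_j$ are given by $*$-polynomials in $s_1,\dots,s_{j-1}$ and the coefficients of $\xi_1,\dots,\xi_j$. These $*$-polynomials depend only on $J$, $D$ and $j$.*

*Proof.* Split $\xi_j=\xi_j^++\xi_j^-$ into positive and negative frequencies. The $L^1$ bound for the Dirichlet kernel gives $\|\xi_j^-\|_\infty\le M:=C\log(2D)$, and we may assume $M\ge1$. Put $R=M\sqrt{6J}$. For $\nu\in\mathbb N$ define the $*$-polynomial
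$$q(S)=S^2\,\frac{1-(1-|S|^2/R^2)^\nu}{|S|^2}.$$
For $|S|\le R$ we have $|q(S)|\le1$ and $S-\bar Sq(S)=S(1-|S|^2/R^2)^\nu$. Fix $\nu$ so large that $|S-\bar Sq(S)|\le1$ for $|S|\le R$.

Set $S_0=0$ and
$$P_j=\xi_j^++q(S_{j-1})\,\overline{\xi_j^-},\qquad S_j=S_{j-1}+\xi_j(s_j)-P_j(s_j).$$
These $P_j$ have the required form and dependence.

Suppose that $S=S_{j-1}$ satisfies $|S|\le R$, and put $a=\xi_j^-(s_j)$. The increment $d=S_j-S$ equals $a-q(S)\bar a$. Hence $|d|\le2M$ and
$$\operatorname{Re}(\bar Sd)=\operatorname{Re}\big((S-\bar Sq(S))\,\bar a\big)\le M .$$
Thus $|S_j|^2\le|S|^2+6M^2$. By induction, $|S_j|^2\le6jM^2\le R^2$ for all $j\le J$. ∎

**Lemma 2.** *Let $J,N,L\in\mathbb N$ and $0<\varepsilon\le1$. Let $p$ be a convex combination of characters of $\mathbb T^J$ with exponents in $[-N,N]^J$. If*
$$4\,(14JN/\varepsilon)^J\,e^{-L\varepsilon^2/16}<1,$$
*then there are characters $\gamma_1,\dots,\gamma_L$ occurring in $p$, with repetitions allowed, such that $\|p-\frac1L\sum_i\gamma_i\|_\infty\le\varepsilon$.*

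*Proof.* Choose the $\gamma_i$ independently, with the coefficients of $p$ as probabilities. By Hoeffding's inequality for real and imaginary parts, the error at a given point exceeds $\varepsilon/2$ with probability at most $4e^{-L\varepsilon^2/16}$.

Take the product grid with $\lceil4\pi JN/\varepsilon\rceil\le14JN/\varepsilon$ equally spaced points in each coordinate. By the union bound, some choice has error at most $\varepsilon/2$ on the whole grid. The error is $2JN$-Lipschitz for the maximum of the angular distances, so it is at most $\varepsilon$ everywhere. ∎

The last lemma is standard.

**Lemma 3.** *Let $Y$ be a Banach space, let $W\subset Y^*$ be a subspace that separates points, and let $K\subset Y$ be compact. Then every $\varphi\in Y^*$ can be approximated uniformly on $K$ by elements of $W$.*

*Proof.* Otherwise some complex measure $\mu$ on $K$ annihilates $W$ but not $\varphi$. The Bochner integral $\int_Ky\,d\mu(y)$ is then a nonzero vector annihilated by $W$. ∎

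## 3. Proof of Theorem D

### 3.1. Weights on a tree

For $n\ge0$ let $V_n$ be the set of the $2^n$ dyadic subintervals of $[0,1)$ of length $2^{-n}$. Put $V_{\le n}=V_0\cup\dots\cup V_n$. The *children* of an interval are its two halves.

Write $u\prec v$ if $u\subsetneq v$ or if $u$ lies entirely to the left of $v$. This is a total order: compare right endpoints first and lengths second. Children precede their parent.

Put
$$L_n=2^{4n},\qquad D_n=2^{6n},\qquad N_n=2^{14n},\qquad \chi_n(s)=\Big(\frac{2+s+\bar s}{4}\Big)^{N_n}\quad(s\in\mathbb T).$$
Each $\chi_n$ is a convex combination of characters. For $|\alpha|\le\pi$ we have $0\le\chi_n(e^{i\alpha})\le e^{-N_n\alpha^2/\pi^2}$. Treating $|\alpha|\le2^{-7n}$ and $|\alpha|>2^{-7n}$ separately gives
$$\min(1,D_n|\alpha|)\le2^{-n}+C\big(1-\chi_n(e^{i\alpha})\big),\qquad|\alpha|\le\pi.\tag{1}$$

For $v\in V_n$ and $\tau\in\mathbb T^{V_{\le n}}$ define
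$$p_v(\tau)=\prod_{u\in V_n,\ u\prec v}\chi_n(\tau_u),\qquad\rho_v(\tau)=\prod_{a\in V_{\le n},\ a\supseteq v}p_a(\tau).$$
Both involve only variables $\tau_u$ with $u$ to the left of $v$. Both equal $1$ when all $\tau_u=1$. We have $0\le\rho_v\le p_v\le1$, and $\rho_u=\rho_vp_u$ if $u$ is a child of $v$. Moreover
$$\sum_{v\in V_n}\rho_v(\tau)\big(1-\chi_n(\tau_v)\big)\le\sum_{v\in V_n}p_v(\tau)\big(1-\chi_n(\tau_v)\big)\le1,\tag{2}$$
because the second sum telescopes.

For each $n\ge 0$ and $u\in V_{n+1}$, fix characters $\gamma_{u,1},\dots,\gamma_{u,L_n}$ in the variables indexed by $\{u'\in V_{n+1}:u'\prec u\}$, such that
$$\Big\|p_u-\frac1{L_n}\sum_{i=1}^{L_n}\gamma_{u,i}\Big\|_\infty\le C2^{-n}.\tag{3}$$
For large $n$ they exist by Lemma 2 with $J=2^{n+1}$, $N=N_{n+1}$ and $\varepsilon=2^{-n}$. Indeed, $L_n\varepsilon^2=4^n$, while $J\log(14JN/\varepsilon)=O(n2^n)$. For the finitely many remaining $n$, take trivial characters and enlarge $C$.

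### 3.2. A recursion

Let
$$\Omega=\{(m,h):\ m\in\mathbb N,\ h\in\mathbb T^{V_{\le m}}\}.$$
Given $(m,h)\in\Omega$, we define trigonometric polynomials $f_v$ on $\mathbb T$ and numbers
$$c_v=f_v(h_v^2)\qquad(v\in V_{\le m}),$$
starting at level $m$ and moving to the root.

- If $v\in V_m$, put $f_v(s)=s^{D_m}$.
- If $v\in V_n$ with $n<m$, divide $\mathbb T$ into $2L_n$ equal arcs. Label them by the pairs $(u,i)$, where $u$ is a child of $v$ and $1\le i\le L_n$. The arcs and labels are fixed independently of $(m,h)$. Let $\phi_v$ be the step function with value $\gamma_{u,i}(h)\,c_u$ on the arc $(u,i)$, and put $f_v=F_{D_n}*\phi_v$.

Induction gives the following properties for $v\in V_n$.

**(a)** $\|f_v\|_\infty\le1$ and $\deg f_v\le D_n$. If $n<m$, then $\|\phi_v\|_\infty\le 1$ and $\deg f_v<D_n$.

**(b)** For fixed $m$, the coefficients of $f_v$ are trigonometric polynomials in the variables $h_u$ with $u\prec v$.

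Since $\phi_v$ has at most $2L_n$ jumps, $\|\phi_v(e^{it}\cdot)-\phi_v\|_2\le C(L_n|t|)^{1/2}$. Integrate this against $F_{D_n}$, using $F_D(e^{it})\le\min(D,\pi^2/(Dt^2))$ for $|t|\le\pi$. The result is
$$\|f_v-\phi_v\|_2\le C(L_n/D_n)^{1/2}=C2^{-n}\qquad(n<m).\tag{4}$$

### 3.3. Comparing consecutive levels

Let $\omega=(l,h)$ and $\omega'=(m,h')$ be points of $\Omega$. Primes mark the objects built from $\omega'$. Put $r=\min(l,m)$ and $\tau_v=h_v\overline{h'_v}$ for $v\in V_{\le r}$. For $0\le n\le r$ define
$$B_n=2^{-n}\sum_{v\in V_n}\rho_v(\tau)\,c_v\overline{c'_v},\qquad\widetilde B_n=2^{-n}\sum_{v\in V_n}\rho_v(\tau)\,\langle f_v,f'_v\rangle .$$
All estimates below are uniform in $\omega$ and $\omega'$.

**Step 1: $\widetilde B_n$ is close to $B_{n+1}$.** Let $n<r$ and $v\in V_n$. Since $\gamma(h)\overline{\gamma(h')}=\gamma(\tau)$ for every character,
$$\langle\phi_v,\phi'_v\rangle=\frac12\sum_{u\text{ child of }v}\Big(\frac1{L_n}\sum_i\gamma_{u,i}(\tau)\Big)c_u\overline{c'_u}.$$
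By (3) and (4),
$$\Big|\langle f_v,f'_v\rangle-\frac12\sum_{u\text{ child of }v}p_u(\tau)\,c_u\overline{c'_u}\Big|\le C2^{-n}.$$
Multiply by $2^{-n}\rho_v$, sum over $v$, and use $\rho_vp_u=\rho_u$. This gives
$$|\widetilde B_n-B_{n+1}|\le C2^{-n}\qquad(n<r).\tag{5}$$

**Step 2: the last level.** Let $v\in V_r$. If $l=m$, then $f_v=f'_v=s^{D_r}$. If $l\ne m$, one of the two is $s^{D_r}$ and the other has degree less than $D_r$, so they are orthogonal. Hence
$$\widetilde B_r=\delta_{lm}\,\beta_r(\tau),\qquad\text{where }\ \beta_r=2^{-r}\sum_{v\in V_r}\rho_v.\tag{6}$$

**Step 3: $B_n-\widetilde B_n$ is nearly analytic.** Let $n\le r$. For $v\in V_n$ put
$$s_v=h_vh'_v,\qquad\xi_v(s)=\rho_v(\tau)\big(f_v(s)\overline{f'_v(s)}-\langle f_v,f'_v\rangle\big).$$
Write $\tau_v=e^{i\alpha_v}$ with $|\alpha_v|\le\pi$. Then $h_v^2=s_ve^{i\alpha_v}$ and $(h'_v)^2=s_ve^{-i\alpha_v}$. Bernstein's inequality and (a) give
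$$\big|c_v\overline{c'_v}-f_v(s_v)\overline{f'_v(s_v)}\big|\le2\min(1,D_n|\alpha_v|).$$
By (1) and (2) it follows that
$$\Big|B_n-\widetilde B_n-2^{-n}\sum_{v\in V_n}\xi_v(s_v)\Big|\le C2^{-n}.$$

Each $\xi_v$ has mean zero, degree at most $2D_n$, and supremum norm at most $2$. Apply Lemma 1 with $J=2^n$ and $D=2D_n$, listing $V_n$ in the order $\prec$. With the resulting polynomials $P_v$, put
$$G_n=2^{-n}\sum_{v\in V_n}P_v(h_vh'_v).$$
Then
$$|B_n-\widetilde B_n-G_n|\le C(n+1)2^{-n/2}\qquad(n\le r).\tag{7}$$

By (b) and the definition of $\rho_v$, the coefficients of $\xi_v$ involve only the variables $h_u,h'_u$ with $u\prec v$. By Lemma 1 the same holds for the coefficients of $P_v$. So for fixed $l,m$, the function $G_n$ is a finite linear combination of monomials
$$\Big(h_v^{\,j}\prod_{u\prec v}h_u^{a_u}\Big)\Big((h'_v)^j\prod_{u\prec v}(h'_u)^{a'_u}\Big),\qquad j\ge1,\quad a_u,a'_u\in\mathbb Z.\tag{8}$$

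### 3.4. Telescoping

Extend $B_n$, $\widetilde B_n$ and $G_n$ by zero to the pairs $(\omega,\omega')$ with $r<n$. We claim that each has finite rank on all of $\Omega\times\Omega$.

For $\omega=(l,h)$ with $l\ge n$, let $\Phi_n(\omega)$ be the list consisting of the numbers $h_v$ for $v\in V_{\le n}$ and the Fourier coefficients $\widehat{f_v}(j)$ for $v\in V_n$, $|j|\le D_n$. Its length depends only on $n$, and its entries have modulus at most $1$.

On the product set $\{l\ge n\}\times\{m\ge n\}$, each of $B_n$, $\widetilde B_n$, $G_n$ is a $*$-polynomial in $\Phi_n(\omega)$ and $\Phi_n(\omega')$. This $*$-polynomial does not depend on $l$ or $m$. Expanding it into monomials proves the claim.

The indicator $\mathbf 1_{r>n}=\mathbf 1_{l>n}\mathbf 1_{m>n}$ has rank one. Therefore
$$e_n=(B_n-\widetilde B_n-G_n)+\mathbf 1_{r>n}\,(\widetilde B_n-B_{n+1})$$
has finite rank. By (5) and (7), $\sum_n\|e_n\|_\infty<\infty$.

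Put $G=\sum_{n=0}^rG_n$. Summing the $e_n$ and using (6), we obtain
$$G+\delta_{lm}\,\beta_r(\tau)=B_0-\sum_{n=0}^\infty e_n.\tag{9}$$
Hence the left side is an approximable kernel on $\Omega$.

### 3.5. Passing to one variable

For fixed $l$, only $G_0,\dots,G_l$ can be nonzero, and the entries of $\Phi_n(l,h)$ are trigonometric polynomials in $h$. So there is $d_l\in\mathbb N$ such that, for every $\omega'\in\Omega$, both $G((l,h),\omega')$ and $G(\omega',(l,h))$ have degree at most $d_l$ in each variable $h_u$.

List $V_{\le l}$ as $v_0\prec v_1\prec\cdots$. Map $(l,z)\in\Sigma$ to the point $(l,h)\in\Omega$ with
$$h_{v_i}=z^{\,l(d_l+1)^i}.$$
Let $k$ be the pullback of the kernel (9) under this map in both variables. It is approximable.

Consider a monomial (8) that occurs in $G$, with $v=v_i$. Its first factor becomes a power of $z$ with exponent at least
$$l\Big((d_l+1)^i-d_l\sum_{i'<i}(d_l+1)^{i'}\Big)=l.$$
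Likewise its second factor becomes a power of $w$ with exponent at least $m$. Thus $G$ becomes a polynomial $A_{lm}\in z^lw^m\mathbb C[z,w]$.

If $l=m$, each $\tau_v$ becomes a power of $z\bar w$. So $\beta_m(\tau)$ becomes $b_m(z\bar w)$, where $b_m$ is a trigonometric polynomial with $0\le b_m\le1$ and $b_m(1)=1$. This proves Theorem D. ∎

## 4. Proof of Theorem A

**The couples.** Let $\mathcal L$ be the space of sequences $x=(x_m)_{m\in\mathbb N}$ of formal Laurent series $x_m(w)=\sum_ax_{m,a}w^a$, with the topology of coefficientwise convergence. For real $t$, let $x_m^{[t]}$ be the formal Fourier series $x_m(e^{-t}\zeta)$, $\zeta\in\mathbb T$. For $j=0,1$ put
$$X_j=\Big\{x\in\mathcal L:\ \sum_m\|x_m^{[j]}\|_{L^1}<\infty\Big\},\qquad Y_j=\Big\{y\in\mathcal L:\ \sup_l\|y_l^{[j]}\|_{L^\infty}<\infty\Big\},$$
with the indicated norms. These Banach spaces embed continuously in $\mathcal L$. Up to reindexing, they form the test couples of [Cw2, CKM].

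**The operator.** Let $A^*_{lm}$ be $A_{lm}$ with conjugated coefficients. Define the Laurent polynomials
$$K_{lm}(z,w)=A_{lm}(z,w)+\delta_{lm}b_m(z/w)+A^*_{lm}\Big(\frac1{ez},\frac1{ew}\Big)=\sum_{a,b}K_{lm}^{a,b}z^aw^b.$$
For $0\le t\le1$ and $\zeta,\eta\in\mathbb T$, put $K^{[t]}_{lm}(\zeta,\eta)=K_{lm}(e^{-t}\zeta,e^{-t}\eta)$. Then
$$K^{[t]}_{lm}(\zeta,\eta)=A_{lm}(e^{-t}\zeta,e^{-t}\eta)+\delta_{lm}b_m(\zeta\bar\eta)+\overline{A_{lm}(e^{t-1}\zeta,e^{t-1}\eta)}.\tag{10}$$
The maximum principle, applied to $A_{lm}/(z^lw^m)$, gives
$$|A_{lm}(e^{-t}\zeta,e^{-t}\eta)|\le Ce^{-t(l+m)}\qquad(t\ge0).\tag{11}$$

Let $k_1$ be the kernel on $\Sigma$ with blocks $A_{lm}(\zeta/e,\eta/e)$. It is approximable, by (11) and because each block has finite rank. Since $b_m$ is real on $\mathbb T$, (10) gives
$$K^{[0]}=k+\overline{k_1},\qquad K^{[1]}=\bar k+k_1.$$
So both endpoint kernels are approximable.

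Define $T_j:X_j\to Y_j$ by
$$(T_jx)_l^{[j]}(\zeta)=\sum_m\int_{\mathbb T}K^{[j]}_{lm}(\zeta,\eta)\,x_m^{[j]}(\eta)\,d\eta.$$
The columns of $K^{[j]}$ form a relatively compact set. The column indexed by $(m,\eta)$ is pointwise continuous in $\eta$, and hence norm continuous by relative compactness. So $T_j$ maps the unit ball into the closed absolutely convex hull of the columns, and $T_j$ is compact.

The coefficient of $z^a$ in $(T_jx)_l$ is
$$\sum_m\Big(\sum_bK^{a,b}_{lm}\,x_{m,-b}\Big),\tag{12}$$
where the inner sums are finite and the outer sum converges absolutely. This does not depend on $j$. Hence $T_0$ and $T_1$ agree on $X_0\cap X_1$ and define one operator $T$ on $X_0+X_1$.

**Failure of compactness.** Fix $\theta\in(0,1)$, and write $\|\cdot\|_\theta$ for the interpolation norms. Since $b_m(1)=1$, there is a Fejér kernel $Q_m$ with
$$\int b_m(\bar\eta)Q_m(\eta)\,d\eta\ge\tfrac12.$$
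For $\lambda\in\mathbb C$, let $x^m(\lambda)\in X_0\cap X_1$ have $m$-th entry $Q_m(e^\lambda w)$ and all other entries zero. This is an entire function of $\lambda$, bounded on the strip $0\le\operatorname{Re}\lambda\le1$. Its $X_j$-norm is $1$ on the line $\operatorname{Re}\lambda=j$. Hence $x^m:=x^m(\theta)$ satisfies $\|x^m\|_\theta\le1$.

Next, if $y\in[Y_0,Y_1]_\theta$ and $y_l$ is a Laurent polynomial, then
$$|y_l(e^{-\theta})|\le\|y\|_\theta.\tag{13}$$
To see this, let $\Psi$ be a function in Calderón's class for $(Y_0,Y_1)$ with $\Psi(\theta)=y$. The scalar function
$$\lambda\mapsto\sum_{|a|<N}\Big(1-\frac{|a|}N\Big)\Psi(\lambda)_{l,a}\,e^{-a\lambda}$$
is bounded and continuous on the strip, and analytic inside. On $\operatorname{Re}\lambda=j$ it is a value of a Fejér mean of $\Psi(\lambda)_l^{[j]}$, so its modulus is at most $\|\Psi\|$. Apply the three lines theorem, let $N\to\infty$, and take the infimum over $\Psi$. This proves (13).

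Each $(Tx^m)_l$ is a Laurent polynomial. Put $c=\min(\theta,1-\theta)$. By (12), (10) and (11),
$$(Tx^m)_l(e^{-\theta})=\int K^{[\theta]}_{lm}(1,\eta)Q_m(\eta)\,d\eta=\delta_{lm}\int b_m(\bar\eta)Q_m(\eta)\,d\eta+O(e^{-c(l+m)}).$$
Now (13) with $l=m$ gives $\|Tx^m-Tx^{m'}\|_\theta\ge1/4$ for all sufficiently large $m\ne m'$. So $T$ is not compact between the interpolation spaces.

**Reflexive spaces.** We use the following form of the factorization theorem of [DFJP]: every compact subset $K$ of a Banach space $Y$ is a compact subset of some separable reflexive Banach space that is compactly embedded in $Y$. To obtain this form, place $K$ in the closed absolutely convex hull of a null sequence of nonzero vectors $y_n$. Apply the construction of [DFJP] to the corresponding hull of the vectors $y_n/\|y_n\|^{1/2}$, and take the closed span of $K$ in the resulting space.

Apply this twice to $\overline{T(B_{X_j})}\subset Y_j$. We obtain separable reflexive spaces $Z_j\subset W_j\subset Y_j$ such that both inclusions are compact and $T:X_j\to Z_j$ is bounded. The noncompact operator $T:[X_0,X_1]_\theta\to[Y_0,Y_1]_\theta$ factors through the inclusion $[Z_0,Z_1]_\theta\subset[W_0,W_1]_\theta$. So this inclusion is not compact for any $\theta$. ∎

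## 5. Proof of Theorem B

**Step 1: $E=\ell^\infty(H^\infty)$ fails AP.** Regard $E$ and $Z=\ell^\infty(C(\mathbb T))$ as closed subspaces of $\ell^\infty(L^\infty(\mathbb T))$. The columns $g_{m,w}=k(\cdot,(m,w))$ have compact closure $\mathcal K$ in $Z$. Put
$$\mathcal K_\infty=\bigcap_N\overline{\{g_{m,w}:\ m\ge N,\ w\in\mathbb T\}}.$$
For $m\ne l$, the $l$-th entry of $g_{m,w}$ is an analytic polynomial. So $\mathcal K_\infty$ is a compact subset of $E$. Compactness of $\mathcal K$ also gives
$$\sup_w\operatorname{dist}(g_{m,w},\mathcal K_\infty)\to0\qquad(m\to\infty).\tag{14}$$

Suppose that $E$ has AP. Then there are finitely many $\varphi_i\in E^*$ and $y_i=(y_{i,l})_l\in E$ such that $Rg=\sum_i\varphi_i(g)y_i$ satisfies $\|Rg-g\|\le1/4$ on $\mathcal K_\infty$. Extend the $\varphi_i$ to $\ell^\infty(L^\infty)$ by the Hahn–Banach theorem. By (14), $\|Rg_{m,w}-g_{m,w}\|\le1/2$ for all large $m$ and all $w$.

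The evaluations at points of $\Sigma$ separate the points of $Z$. By Lemma 3, applied to $\mathcal K\subset Z$, there are finite linear combinations $\psi_i$ of these evaluations such that
$$\Big\|\sum_i\psi_i(g_{m,w})\,y_i-g_{m,w}\Big\|\le\frac34\tag{15}$$
for all large $m$ and all $w$.

Fix such an $m$ that also exceeds the first coordinate of every evaluation point used. Then $a_i(w)=\psi_i(g_{m,w})$ is a linear combination of functions $A_{lm}(z_0,w)$. So $a_i$ is an analytic polynomial with $a_i(0)=0$. The $m$-th entry of (15) says that, for every $w$ and almost every $z$,
$$\Big|\sum_ia_i(w)\,y_{i,m}(z)-A_{mm}(z,w)-b_m(z\bar w)\Big|\le\frac34.$$
Use this for a countable dense set of $w$. By continuity in $w$, for almost every $z$ the inequality holds for all $w$. Taking $w=z$ gives
$$\Big|\sum_ia_i(z)\,y_{i,m}(z)-A_{mm}(z,z)-1\Big|\le\frac34\quad\text{a.e. on }\mathbb T.$$
The function $\sum_ia_i(z)y_{i,m}(z)-A_{mm}(z,z)$ belongs to $H^\infty$ and vanishes at $0$, so its integral is zero. Integrating gives $1\le3/4$, a contradiction.

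**Step 2: $E$ is isomorphic to a complemented subspace of $H^\infty$.** This follows from Wojtaszczyk's theorem [Wo], and we include a direct proof. Identify $H^\infty$ conformally with $H^\infty(\mathbb H)$, where $\mathbb H$ is the upper half-plane. Put
$$t_l=100\cdot2^l,\qquad z_l(\zeta)=\frac{\zeta-t_l-i}{\zeta-t_l+i}.$$
Each $z_l$ maps $\mathbb H$ conformally onto $\mathbb D$, and $|1-z_l(\zeta)|=2/|\zeta-t_l+i|\le2$.

For $l\ne m$, at each point the smaller of $|1-z_l|$ and $|1-z_m|$ is at most $4/|t_l-t_m|\le0.08\cdot2^{-l}$. Consequently
$$\sum_l|1-z_l|\le3,\qquad|1-z_m|\sum_{l\ne m}|1-z_l|\le0.16.\tag{16}$$
For the first bound, compare each term with a largest one.

Define $U:E\to H^\infty(\mathbb H)$ and $W:H^\infty(\mathbb H)\to E$ by
$$Uy=\sum_l(1-z_l)\,y_l(z_l^2),\qquad(WF)_m(z^2)=\text{the even part of }(1-z)\Big(1+\frac z2\Big)F(z_m^{-1}(z)).$$
Both operators are bounded. The polynomial $(1-z)^2(1+z/2)=1-\frac32z+\frac12z^3$ has even part $1$. So the term $l=m$ contributes exactly $y_m$ to $(WUy)_m$. By (16), the other terms contribute at most $\frac32\cdot0.16\,\|y\|$.

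Thus $\|WU-I\|<1$. It follows that $U$ is an isomorphic embedding and that $U(WU)^{-1}W$ is a projection onto its range. Since AP passes to complemented subspaces, $H^\infty$ fails AP. ∎

**Corollary.** *If $B$ is the open unit ball of a nonzero complex Banach space, then $H^\infty(B)$ fails AP. This includes all Euclidean balls and polydiscs.*

*Proof.* Choose $x$ and $x^*$ of norm one with $x^*(x)=1$. The maps $f\mapsto f\circ x^*$ and $F\mapsto(z\mapsto F(zx))$ exhibit $H^\infty(\mathbb D)$ as a complemented subspace of $H^\infty(B)$. ∎

## 6. Proof of Theorem C

We use Cwikel's periodic description of the complex method [Cw1], together with Fejér summation. It gives a constant $C_\theta$ with the following property. Every element of the unit ball of $[X_0,X_1]_\theta$ is a norm limit of values $f(e^\theta)$, where $f$ is a Laurent polynomial with coefficients in $X_0\cap X_1$ and $\|f(z)\|_{X_j}\le C_\theta$ on $|z|=e^j$, $j=0,1$.

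We also use the standard inequality
$$\|g(e^\theta)\|_\theta\le\Big(\sup_{|z|=1}\|g(z)\|_{Y_0}\Big)^{1-\theta}\Big(\sup_{|z|=e}\|g(z)\|_{Y_1}\Big)^\theta\tag{17}$$
for Laurent polynomials $g$ with coefficients in $Y_0\cap Y_1$.

Suppose that $T$ is not compact at $\theta$. After scaling, we obtain such polynomials $g_n=Tf_n$, a number $\delta>0$ and a compact set $K\subset Y_0^\circ$ with
$$g_n(\mathbb T)\subset K,\qquad\sup_{|z|=e}\|g_n(z)\|_{Y_1}\le1,\qquad\|g_n(e^\theta)-g_{n'}(e^\theta)\|_\theta\ge\delta\quad(n\ne n').$$

Let $\varepsilon>0$. By AP there is a finite rank operator $Py=\sum_i\varphi_i(y)y_i$ on $Y_0^\circ$ with $\sup_{y\in K}\|Py-y\|_{Y_0}<\varepsilon$. By density we may take $y_i\in Y_0\cap Y_1$. Since $(Y_0+Y_1)^*$ separates the points of $Y_0^\circ$, Lemma 3 lets us take $\varphi_i\in(Y_0+Y_1)^*$. So $P$ maps $Y_0+Y_1$ boundedly into a finite dimensional subspace of $Y_0\cap Y_1$.

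Write $Pg_n(z)=\sum_\nu a_{n,\nu}z^\nu$. Cauchy's estimates on the two circles give
$$\|a_{n,\nu}\|_{Y_0\cap Y_1}\le C_P\min(1,e^{-\nu}),$$
with $C_P$ independent of $n$ and $\nu$. Pass to a subsequence along which $a_{n,\nu}$ converges for every $\nu$.

Put $u_n=g_n-g_{n+1}$. Split $Pu_n=q_n^-+q_n^+$ into the terms with $\nu<0$ and those with $\nu\ge0$. By dominated convergence, in the norm of $Y_0\cap Y_1$, we have $q_n^+\to0$ uniformly on $|z|=1$ and $q_n^-\to0$ uniformly on $|z|\ge e^\theta$.

On $|z|=1$, the polynomial $u_n-q_n^-=(u_n-Pu_n)+q_n^+$ has $Y_0$-norm at most $2\varepsilon+o(1)$. On $|z|=e$ its $Y_1$-norm is at most $2+o(1)$. Since $q_n^-(e^\theta)\to0$, inequality (17) gives
$$\delta\le\limsup_n\|u_n(e^\theta)\|_\theta\le2\varepsilon^{1-\theta}.$$
This is false for small $\varepsilon$. ∎

## References

[BL] J. Bergh, J. Löfström, *Interpolation Spaces. An Introduction*, Springer, 1976.

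[BR] J. Bourgain, O. Reinov, On the approximation properties for the space $H^\infty$, *Math. Nachr.* 122 (1985), 19–27.

[Br] A. Brudnyi, Banach-valued holomorphic functions on the maximal ideal space of $H^\infty$, arXiv:1103.2347.

[Ca] A. P. Calderón, Intermediate spaces and interpolation, the complex method, *Studia Math.* 24 (1964), 113–190.

[CKS] F. Cobos, T. Kühn, T. Schonbek, One-sided compactness results for Aronszajn–Gagliardo functors, *J. Funct. Anal.* 106 (1992), 274–313.

[Cw1] M. Cwikel, Complex interpolation spaces, a discrete definition and reiteration, *Indiana Univ. Math. J.* 27 (1978), 1005–1009.

[Cw2] M. Cwikel, Real and complex interpolation and extrapolation of compact operators, *Duke Math. J.* 65 (1992), 333–343.

[Cw3] M. Cwikel, Complex interpolation of compact operators mapping into lattice couples, *Proc. Estonian Acad. Sci.* 59 (2010), 19–28.

[CJ] M. Cwikel, S. Janson, Complex interpolation of compact operators mapping into the couple $(FL^\infty,FL_1^\infty)$, arXiv:math/0606551.

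[CK] M. Cwikel, N. J. Kalton, Interpolation of compact operators by the methods of Calderón and Gustavsson–Peetre, *Proc. Edinburgh Math. Soc.* 38 (1995), 261–276.

[CKM] M. Cwikel, N. Krugljak, M. Mastyło, On complex interpolation of compact operators, *Illinois J. Math.* 40 (1996), 353–364.

[CR] M. Cwikel, R. Rochberg, Nigel Kalton and complex interpolation of compact operators, arXiv:1410.4527; and Lecture notes on complex interpolation of compactness, arXiv:1411.0171.

[Da] A. M. Davie, The approximation problem for Banach spaces, *Bull. London Math. Soc.* 5 (1973), 261–266.

[DFJP] W. J. Davis, T. Figiel, W. B. Johnson, A. Pełczyński, Factoring weakly compact operators, *J. Funct. Anal.* 17 (1974), 311–327.

[En] P. Enflo, A counterexample to the approximation problem in Banach spaces, *Acta Math.* 130 (1973), 309–317.

[Fo] J. J. F. Fournier, An interpolation problem for coefficients of $H^\infty$ functions, *Proc. Amer. Math. Soc.* 42 (1974), 402–408.

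[Jo] P. W. Jones, BMO and the Banach space approximation problem, *Amer. J. Math.* 107 (1985), 853–893.

[Ma] J. J. Marín, The bounded approximation property in Banach function lattices, interpolation of the essential norm, and applications, arXiv:2611.14807.

[Pe] A. Pełczyński, *Banach Spaces of Analytic Functions and Absolutely Summing Operators*, CBMS 30, Amer. Math. Soc., 1977.

[Pu] E. Pustylnik, A new approach to interpolation of compact linear operators, arXiv:2605.00530.

[SSV] W. Sickel, L. Skrzypczak, J. Vybíral, Complex interpolation of weighted Besov- and Lizorkin–Triebel spaces (long version), arXiv preprint, December 2012.

[Sz] A. Szankowski, $B(H)$ does not have the approximation property, *Acta Math.* 147 (1981), 89–108.

[Wo] P. Wojtaszczyk, On projections in spaces of bounded analytic functions with applications, *Studia Math.* 65 (1979), 147–173.
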